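\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{cor}[teor]{Corollary}
\def\R{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}

\title[Persistence of Non-Uniform Hyperbolicity]{Persistence of Non-Uniform Hyperbolicity under Typical Smooth Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be any $C^{1+\alpha}$ volume preserving or symplectic diffeomorphism of a closed manifold. We compose $f$ with a small random diffeomorphism, which is chosen once and then kept fixed under iteration. We show that the integrated Lyapunov exponents of the perturbed map converge in probability to those of $f$. The perturbation can be $C^\infty$, and no invariant cones or dominated splitting are assumed. This gives a probabilistic form of Pesin's conjecture on the persistence of nonzero exponents, and shows that positive metric entropy is not shy in any $C^\infty$-open set where it occurs. The results apply to the Katok map and to the conservative examples derived from it.
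\end{abstract}

\maketitle

\section{Introduction}

Most known examples of non-uniformly hyperbolic systems on arbitrary manifolds come from the \textit{smooth realization problem}. Katok \cite{K} slowed down a toral automorphism near finitely many points, and obtained Bernoulli diffeomorphisms with nonzero Lyapunov exponents on all surfaces. Dolgopyat and Pesin \cite{DP} reached every dimension. Later work describes the statistics of such maps. Pesin, Senti and Shahidi \cite{PSS} proved polynomial decay of correlations on surfaces, and Burgos \cite{Bu} proved polynomial bounds for slowed-down attractors.

These maps are built with great precision, and their analysis uses invariant cones that an arbitrarily small perturbation can destroy. The question behind the whole program is whether the behavior they display is exceptional. Pesin conjectured that it is not: near a volume preserving $C^{1+\alpha}$ diffeomorphism with nonzero exponents, a generic map should have nonzero exponents on a set of positive volume (see \cite{P2}). Herman \cite{H} asked about positive metric entropy near the identity.

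In the $C^1$ topology the exponents do not persist. The Bochi--Ma\~n\'e theorem \cite{Bo} says that a generic area preserving map is Anosov or has zero exponents, and \cite{BV, ACW} give versions in higher dimension. In higher regularity, persistence has been obtained in the presence of partial hyperbolicity, as in \cite{SW, BC}. Berger and Turaev \cite{BT} answered Herman's question by creating chaotic islands, but their maps have exact heteroclinic connections, and the construction does not say how large the set of such maps is. Much more is known when a new perturbation is drawn independently at each iterate \cite{LY, BXY}. The resulting system is then no longer a single diffeomorphism.

We show that a single perturbation, drawn once, is enough. The random diffeomorphism is a product of small independent bumps at all scales (see Section \ref{setting}).

\begin{teor}\label{intro1}
Let $f$ be a $C^{1+\alpha}$ volume preserving or symplectic diffeomorphism of a closed manifold. The integrated Lyapunov exponents of $\Phi\circ f$ converge in probability to those of $f$ as the size of the random diffeomorphism $\Phi$ tends to zero. If $f$ is ergodic with nonzero exponents, then with probability tending to one, $\Phi\circ f$ has nonzero exponents on a set of measure tending to one.
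\end{teor}

The second result does not refer to a choice of randomness. Shy sets are the analogue of null sets in infinite dimension (see Section \ref{defns}).

\begin{teor}\label{intro2}
Let $\mathcal U$ be an open set of $C^\infty$ volume preserving or symplectic diffeomorphisms. If one map in $\mathcal U$ has positive metric entropy, then the set of maps in $\mathcal U$ with positive metric entropy is not shy.
\end{teor}

We do not prove Pesin's conjecture in its Baire category form. We also make no claim about ergodicity or mixing of the perturbed maps, which may have small elliptic islands. Invariance of volume is used throughout, so attractors are not covered.

The proof is an induction on time scales. At a point that an orbit visits only once, a bump acts like independent noise, and prevents the future of the orbit from cancelling the expansion gained in the past. The difficulty is that an orbit may return to the bump and undo its effect. Our main step, Proposition \ref{recurrence}, shows that orbit segments which carry information seldom return. It uses bumps of two different sizes and both directions of time.

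Several ingredients are borrowed. Random perturbations along non-recurrent orbits appear in Kaloshin and Hunt \cite{KH}, and the use of noise to avoid cancellation in \cite{LY, BXY}. The avalanche principle and its use across scales are due to Goldstein and Schlag \cite{GS}. Lemma \ref{curves} is an elementary case of Yomdin's reparametrization \cite{Y}. The relation between information and recurrence follows Ornstein and Weiss \cite{OW}.

Section \ref{defns} fixes notation, Section \ref{setting} describes the perturbation and states the results precisely, and Section \ref{examples} gives applications. Sections \ref{prelim} and \ref{proofs} contain the proofs.

\section{Definitions and Notations}\label{defns}

Let $M$ be a closed connected manifold of dimension $d\geq2$ with a smooth probability measure $\mu$. We choose a Riemannian metric whose volume is $\mu$. A diffeomorphism is \textit{conservative} if it preserves $\mu$, and we set $G=SL(d,\R)$. We treat the symplectic case at the same time. There $\mu$ is the symplectic volume, conservative means symplectic, and $G=Sp(d,\R)$. We fix a finite atlas in which $\mu$, or the symplectic form, is standard.

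\subsection{Lyapunov exponents}
Let $\lambda_1(F,x)\geq\dots\geq\lambda_d(F,x)$ be the exponents of a conservative map $F$. Write $x_t=F^t(x)$ and
$$S_k(a,b)=\log\|\wedge^kD_{x_a}F^{b-a}\|.$$
These quantities are subadditive in the time interval and concave in $k$. They satisfy $S_0=S_d=0$ and $0\leq S_k\leq kS_1$. The \textit{integrated exponents} are
$$\Lambda_k(F)=\int(\lambda_1+\dots+\lambda_k)\,d\mu=\inf_n\frac1n\int S_k(0,n)\,d\mu.$$
In particular $\Lambda_k$ is upper semicontinuous in the $C^1$ topology. For $C^{1+\alpha}$ maps, Pesin's formula \cite{P1} states that $h_\mu(F)=\int\sum_i\lambda_i^+\,d\mu$. Thus $h_\mu(F)>0$ if and only if $\Lambda_1(F)>0$. For surfaces and for symplectic maps, $h_\mu=\Lambda_{d/2}$.

\subsection{Information}
Given a finite partition $\QQ$, let $Z_t$ be the atom containing $x_t$, and let $Z_{[a,b)}=(Z_a,\dots,Z_{b-1})$. For a word $w$, let $[w]$ be the set of points whose itinerary starts with $w$. The \textit{information} of $w$ is $I(w)=-\log\mu[w]$. We often use the following fact. If $w$ has law $P$ and $P'$ is another probability on the same finite set, then
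\begin{equation}\label{ratio}
E\big(P'(w)/P(w)\big)\leq1.
\end{equation}

\subsection{Shy sets}
Let $\mathcal D$ be the Polish group of conservative $C^\infty$ diffeomorphisms. A Borel set $S\subset\mathcal D$ is \textit{shy}, or \textit{Haar null}, if some Borel probability measure on $\mathcal D$ vanishes on $aSb$ for all $a,b\in\mathcal D$. This notion comes from \cite{Ch, HSY}.

\section{Setting and Main Results}\label{setting}

Let $\mathfrak a$ be the Lie algebra of the affine group $\R^d\rtimes G$. For $\zeta\in\mathfrak a$, let $X_\zeta$ be a smooth conservative vector field supported in $B(0,3)$, equal to $\zeta$ on $B(0,2)$, and linear in $\zeta$. It is obtained by cutting off a primitive $(d-2)$-form or a Hamiltonian. Fix an integer $K\geq2$ and a small $\eps=e^{-J}$. The random diffeomorphism is defined as follows.

\begin{enumerate}
\item[(A1)] For each integer $j\geq j_0$ let $r_j=e^{-j}$. Cover $M$ by at most $Ce^{dj}$ chart balls of radius $r_j$, indexed by $\beta$. We call $j$ the \textit{level} of $\beta$, and write $B_\beta(\rho)$ for the concentric ball of radius $\rho r_j$. The balls $B_\beta(4)$ of each level lie in their charts and split into a bounded number of disjoint families.
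\item[(A2)] The amplitude at level $j$ is $a_j=\eps e^{-jK_j}$, where
$$K\leq K_j\leq K+\log^+(j/J).$$
\item[(A3)] The variables $\omega=(\zeta_\beta)$ are independent and uniform in the unit ball of $\mathfrak a$. The \textit{bump} $\phi_\beta$ is the time-one map of $a_jX_{\zeta_\beta}$, rescaled from $B(0,3)$ to $B_\beta(3)$. Let $\phi_j$ be the composition of the bumps of level $j$, taken family by family, and set
$$\Phi=\lim_{j\to\infty}\phi_j\circ\dots\circ\phi_{j_0}.$$
\end{enumerate}

Since $\|\phi_j-\mathrm{id}\|_{C^q}\leq C_qa_je^{(q-1)j}$, the map $\Phi$ is a conservative diffeomorphism with $d_{C^K}(\Phi,\mathrm{id})\leq C\eps$. If $K_j=K+\log^+(j/J)$, then every realization is $C^\infty$. We write $\mathbb P$ and $\mathbb E$ for probability and expectation in $\omega$.

Fix $\alpha\in(0,1]$ and a $C^{1+\alpha}$-bounded set $\GG$ of conservative diffeomorphisms. Unless stated otherwise, constants depend only on $M$, $\alpha$, $\GG$, $K$ and the fixed choices above. For $g\in\GG$ put
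$$F=\Phi\circ g,\qquad L_k(n)=\frac1n\,\mathbb E\int S_k(0,n)\,d\mu.$$
The sequence $L_k(2^i)$ decreases to $\mathbb E\Lambda_k(F)$.

\begin{teor}\label{main1}
Let $f\in\GG$ and $\kappa>0$. If $\eps$ is small enough, then for every $g\in\GG$ with $d_{C^1}(f,g)\leq\eps$ and every $k$,
$$\mathbb E\,|\Lambda_k(\Phi\circ g)-\Lambda_k(f)|<\kappa.$$
If $f$ is ergodic, then also $\mathbb E\int|\lambda_k(\Phi\circ g,x)-\lambda_k(f)|\,d\mu(x)<\kappa$.
\end{teor}

This rests on a rate of convergence for the exponents, valid for all maps in $\GG$.

\begin{teor}\label{main2}
There are $C,\eps_0>0$ such that for all $g\in\GG$, $\eps<\eps_0$, all $k$, and every power of two $N\geq2J$,
$$0\leq L_k(N)-\mathbb E\Lambda_k(F)\leq C\big(\log(N/J)\big)^{-1/10}.$$
\end{teor}

\begin{cor}\label{shy}
Let $\mathcal U\subset\mathcal D$ be open and let $f\in\mathcal U$.
\begin{enumerate}
\item If $h_\mu(f)>0$, then $\{g\in\mathcal U:\Lambda_1(g)>\Lambda_1(f)/2\}$ is not shy.
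\item If $f$ is ergodic with nonzero exponents and $\kappa>0$, then the set of $g\in\mathcal U$ with nonzero exponents on a set of measure greater than $1-\kappa$ is not shy.
\end{enumerate}
\end{cor}

Theorems \ref{intro1} and \ref{intro2} follow from Theorem \ref{main1} and Corollary \ref{shy}.

\section{Examples: the Katok map and surface diffeomorphisms}\label{examples}

\subsection{Maps obtained by slowing down}
The Katok map and the maps of \cite{PSS} are ergodic, area preserving, of class $C^{1+\alpha}$, and have nonzero exponents. By Theorem \ref{main1}, most of their small perturbations have almost the same entropy, and almost the same exponents on most of the surface.

By \cite{K, DP}, every closed manifold of dimension at least two carries a $C^\infty$ volume preserving Bernoulli diffeomorphism with nonzero exponents. So on every such manifold, the diffeomorphisms with nonzero exponents on a set of measure greater than $1-\kappa$ form a set that is not shy.

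\subsection{Surface diffeomorphisms}
Berger and Turaev \cite{BT} proved that a smooth area preserving surface diffeomorphism with a non-hyperbolic periodic point is a $C^\infty$ limit of maps with positive metric entropy. Corollary \ref{shy} turns this approximation into a statement about measure.

\begin{prop}
On a closed oriented surface, positive metric entropy is not shy in any open subset of $\mathcal D$ containing a map with a non-hyperbolic periodic point. In particular this holds in every neighborhood of the identity.
\end{prop}

\section{Properties of the map $F$}\label{prelim}

Let $\bP=\mathbb P\times\mu$, with expectation $\bE$. The map $(\omega,x)\mapsto(\omega,F(x))$ preserves $\bP$. Put
$$\gamma_j=j+\log(1/a_j).$$

\subsection{Isolated times}
For a bump $\beta$ write $F=F_\beta^+\circ\phi_\beta\circ F_\beta^-$. The maps $F_\beta^\pm$ are conservative, are uniformly bounded in $C^{1+\alpha}$, and depend only on the remaining variables $\omega^\beta$. Let $F_\beta=F_\beta^+\circ F_\beta^-$ be the map with this bump removed. We write $\mu_\beta$ for the law of itineraries under $F_\beta$.

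For $a<t\leq b$, let $U_\beta(a,t,b)$ be the event that $x_t\in B_\beta(1)$ and $x_s\notin B_\beta(4)$ for all other $s\in[a,b]$. Call $t$ \textit{$j$-isolated in $[a,b]$} if $d(x_s,x_t)>C_0r_j$ for all other $s\in[a,b]$. We fix $C_0$ so large that this implies $U_\beta(a,t,b)$ for some $\beta$ of level $j$.

The group $G$ has rational coordinates near the identity: solve $\det=1$ for one entry, or use the Cayley transform. Let $\nu$ be normalized Lebesgue measure on a small cube around the identity in these coordinates.

\begin{lem}\label{fresh}
Let $\beta$ have level $j$. On $U_\beta(a,t,b)$, the segments $x_a,\dots,x_{t-1}$ and $x_t,\dots,x_b$ are orbits of $F_\beta$, and $DF=DF_\beta$ at each of their steps. Let $R\in G$ be the derivative of $\phi_\beta$ in the step from $x_{t-1}$ to $x_t$. Given $\omega^\beta$ and $x_a$, the law of $(x_t,R)$ restricted to $U_\beta(a,t,b)$ is at most $e^{C\gamma_j}\mu\times\nu$. Given $\omega^\beta$ and $x_b$, the law of $x_{t-1}$ restricted to this event is at most $e^{C\gamma_j}\mu$.
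\end{lem}

\begin{proof}
The map $F_\beta^+$ moves points by at most $C\eps r_j$. Hence a step that meets the support of $\phi_\beta$ ends in $B_\beta(4)$, which proves the first claim.

The point $x_a$ is independent of $\omega$. On the event, $x_t=F_\beta^+\phi_\beta(z)$, where $z=F_\beta^-F_\beta^{t-1-a}(x_a)$ does not depend on $\zeta_\beta$ and lies in $B_\beta(3/2)$. Near such a point, $\phi_\beta$ is the affine map $\exp(a_j\zeta_\beta)$ in rescaled coordinates. An affine map is determined by its value at $z$ and its linear part. So $(\phi_\beta(z),R)$ has density at most $Ca_j^{-\dim\mathfrak a}r_j^{-d}$. Finally, $F_\beta^+$ preserves $\mu$. The last claim is the same argument for $F^{-1}$.
\end{proof}

\begin{lem}\label{angle}
Suppose $\log n\leq\gamma_j$. Outside an event of probability $e^{-\gamma_j}$, whenever $0\leq a<t<b\leq n$ and $t$ is $j$-isolated in $[a,b]$, we have for all $k$
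$$S_k(a,b)\geq S_k(a,t)+S_k(t,b)-C\gamma_j.$$
\end{lem}

\begin{proof}
We first show that there is $c>0$ such that for all invertible matrices $A_1,A_2$, symplectic in the symplectic case,
\begin{equation}\label{remez}
\nu\big\{R:\|\wedge^k(A_2RA_1)\|\leq\eta\|\wedge^kA_2\|\,\|\wedge^kA_1\|\big\}\leq C\eta^c.
\end{equation}
Let $P(R)$ be the squared Hilbert--Schmidt norm of $\wedge^k(A_2RA_1)$, divided by $\|\wedge^kA_2\|^2\|\wedge^kA_1\|^2$. By the singular value decomposition, some orthogonal $R\in G$ aligns the singular directions of $A_1$ and $A_2$, and there $P(R)\geq1$.

The functions $P$ lie in a fixed finite-dimensional space of analytic functions on the connected group $G$. So their maxima on the support of $\nu$ are bounded below. In our coordinates $P$ is a polynomial of bounded degree divided by a fixed nonvanishing one. A polynomial of degree $q$ is smaller than $\eta$ times its maximum on at most a fraction $C\eta^{1/q}$ of a cube \cite{BG}. This gives \eqref{remez}.

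On $U_\beta(a,t,b)$ we have $D_{x_a}F^{b-a}=A_2RA_1$ in charts. Here $A_1$ is a function of $(\omega^\beta,x_a)$, and $A_2$ is a function of $(\omega^\beta,x_t)$. The logarithms of $\|\wedge^kA_1\|$ and $\|\wedge^kA_2\|$ differ from $S_k(a,t)$ and $S_k(t,b)$ by bounded amounts. Apply Lemma \ref{fresh} and \eqref{remez} with $\eta=e^{-C'\gamma_j}$, where $C'$ is large. Then sum over the at most $Cn^3e^{dj}$ choices of $k,a,t,b,\beta$.
\end{proof}

\subsection{Expansion and information}
For $m\geq1$ let $\varrho=e^{-C_1m}$, where $C_1$ is a large constant. Intersect chart cubes of size comparable to $\varrho$ with a fixed piecewise smooth partition subordinate to the atlas. This gives a partition $\QQ_m$ with the following properties:
\begin{itemize}
\item it has at most $C\varrho^{-d}$ atoms, each of diameter at most $\varrho$;
\item the image of an atom under $F$ meets at most $C$ atoms;
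\item the $\eta$-neighborhood of the boundaries has measure at most $C\eta/\varrho$.
\end{itemize}

\begin{lem}\label{curves}
Fix $\omega$, and let $w$ be a word of length $qm$ for $\QQ_m$ with $\mu[w]>0$. Set $\Sigma=\sum_{i<q}S_1(im,(i+1)m)$. Then
$$\frac1{\mu[w]}\int_{[w]}\Big(S_1(0,qm)-\frac{\Sigma}{1+\alpha}\Big)d\mu\leq I(w)+Cq+Cm.$$
\end{lem}

\begin{proof}
Fix $y\in[w]$ and let $b_i=\|DF^m(F^{im}y)\|\geq1$. Center charts at the points $F^{im}y$, and rescale them by a factor comparable to $\varrho^{-1}$ so that the corresponding atoms lie in the unit ball.

The $C^{1+\alpha}$ norm of $F^m$ is at most $e^{Cm}$. So if $C_1$ is large, $F^m$ is represented on $B(0,2)$ by maps $g_i$ whose derivatives have H\"older seminorm $[Dg_i]_\alpha\leq1$. In particular $\|Dg_i\|\leq Cb_i$, and $\Sigma=\sum\log b_i+O(q)$ on $[w]$.

Call a curve $\sigma\colon[0,1]\to\R^d$ \textit{tame} if $|\sigma'|\leq1$ and $[\sigma']_\alpha\leq1$. Let $\sigma$ be tame and meet the unit ball. Then $[(g_i\circ\sigma)']_\alpha\leq Cb_i$. Cut $[0,1]$ into $Cb_i^{1/(1+\alpha)}$ equal intervals and reparametrize affinely, so that this seminorm is at most $1$ on each piece.

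If a piece has speed $s\geq2$ at some point, its velocity has component at least $s/2$ in a fixed direction. The times it spends in the unit ball therefore lie in an interval of length $4/s$, and after reparametrizing this interval the speed is at most $6$. Thus the part of $g_i\circ\sigma$ in the unit ball is covered by $Cb_i^{1/(1+\alpha)}$ tame subarcs.

Iterate this, starting from a segment parallel to a coordinate axis. The image under $F^{(q-1)m}$ of its intersection with $[w]$ has length at most $C^q\prod b_i^{1/(1+\alpha)}$, in rescaled units. Integrating over parallel segments and summing over the axes gives
$$\int_{[w]}\|DF^{(q-1)m}\|\,d\mu\leq C^q\prod_{i<q}b_i^{1/(1+\alpha)}.$$
Now apply Jensen's inequality. The last $m$ iterates contribute at most $Cm$.
\end{proof}

\subsection{Short times}
The next lemma is deterministic. It provides the base of the induction.

\begin{lem}\label{short}
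Fix $f\in\GG$ and $A\geq1$, and let $N$ be the power of two in $[AJ,2AJ)$. As $\eps\to0$, uniformly over conservative $F$ with $d_{C^1}(F,f)\leq C\eps$,
$$\frac1N\int S_k(0,N)\,d\mu\geq\Lambda_k(f)-o(1).$$
\end{lem}

\begin{proof}
We recall the avalanche principle \cite{GS}. Suppose that $A_1,\dots,A_q$ have norm $1$ and second singular value at most $\eta^2/100$, and that $\|A_{i+1}A_i\|\geq\eta$. Then
\begin{equation}\label{avalanche}
\|A_q\cdots A_1\|\geq(\eta/2)^q.
\end{equation}
Indeed, let $A_iv_i=u_i$ be the top singular vectors. Then $|\langle v_{i+1},u_i\rangle|\geq0.9\eta$. If a unit vector $\xi$ has $|\langle v_i,\xi\rangle|\geq\eta/2$, then $|A_i\xi|\geq\eta/2$, and $A_i\xi$ makes an angle at most $\eta/40$ with the line of $u_i$. So $A_i\xi/|A_i\xi|$ satisfies the same condition with $v_{i+1}$.

Let $m$ be the largest power of two below $cJ$, with $c$ small. For $2m$ iterates, the orbits and derivatives of $F$ and $f$ differ by at most $\eps^\alpha e^{Cm}$, while all singular values are at least $e^{-Cm}$. So the singular values for $F$ and for $f$ agree up to a factor $2$.

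By the Oseledets theorem for $f$, the following holds outside a set of measure $o(1)$. The $i$-th singular values of $DF^m(x)$ and $DF^m(F^mx)$ are $e^{m(\lambda_i(f,x)+o(1))}$, and that of $DF^{2m}(x)$ is $e^{2m(\lambda_i(f,x)+o(1))}$.

Since $F$ preserves $\mu$ and $N/m$ is bounded, for most $x$ this holds at all the points $F^{qm}x$ with $q<N/m$. Comparing consecutive blocks shows that $\lambda_i(f,F^{qm}x)=\lambda_i(f,x)+o(1)$.

Outside a set of arbitrarily small measure, the nonzero gaps $\lambda_k(f,x)-\lambda_{k+1}(f,x)$ are bounded below. At such a gap, apply \eqref{avalanche} to the normalized maps $\wedge^kDF^m(F^{qm}x)$, with $\eta=e^{-o(m)}$. We get
$$S_k(0,N)\geq N\big(\lambda_1(f,x)+\dots+\lambda_k(f,x)-o(1)\big).$$
This also holds for $k=0$ and $k=d$. Between consecutive gaps, the sum of the exponents is affine in $k$ and $S_k$ is concave. So the bound holds for every $k$, and we integrate it.
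\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{proofs}

The inductive step is the following.

\begin{prop}\label{step}
Let $N$ be a power of two such that $u=\log(N/J)$ is sufficiently large. Let $n$ be the least power of two with $\log(n/J)\geq u^2$. Then for all $k$,
$$L_k(N)-L_k(n)\leq Cu^{-1/10}.$$
\end{prop}

\subsection{Choice of scales}
Set $\delta=u^{-1/10}$, and let $D$ be the power of two in $[u^4,2u^4)$. Put $q_1=\lceil\delta^{-1}\rceil$, $q_2=\lceil\delta^{-4}\rceil$ and $B=D^{3q_2+1}$. Let $m_0$ be the least power of two above $Je^{u/2}$.

Since $q_1\log B\leq Cu^{1/2}\log u$, we have $m_0B^{q_1}\leq N$. The function $L_1$ is bounded and monotone along powers of two. So one of the numbers $m=m_0B^i$, $i<q_1$, satisfies
\begin{equation}\label{plateau1}
L_1(m)-L_1(Bm)\leq C\delta.
\end{equation}
From now on, itineraries refer to $\QQ_m$, and $I$ is computed for the given $\omega$. Let $H(t)=\bE I(Z_{[0,t)})$ and $h(t)=H(t)/t$. The function $H$ is concave and $H(t)\leq Cm+Ct$. So $h$ is nonincreasing, and is bounded for $t\geq m$. Hence one of the numbers $\ell=D^{3i+1}m$, $i<q_2$, satisfies
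\begin{equation}\label{plateau2}
h(\ell)-h(D^3\ell)\leq C\delta^4.
\end{equation}
Set
$$\ell'=D\ell,\qquad T=D^2\ell,\qquad j=C_2\ell,\qquad j'=C_2\ell',$$
where $C_2$ is a large integer constant. Then $T\leq Bm\leq N$. For large $u$, condition (A2) and the bound $\ell\geq Je^{u/2}$ give
\begin{equation}\label{sizes}
\gamma_j\leq Cu\ell,\qquad\gamma_{j'}\leq Cu\ell',\qquad\log n\leq\frac{\delta\ell}{100},\qquad\log\frac nT\leq2u^2.
\end{equation}
We consider a short word around time $t$ and the long word preceding it:
$$W_t=Z_{[t-\ell,t+\ell)},\qquad V_t=Z_{[t-\ell-\ell',t-\ell)}.$$
Call $W_t$ \textit{rich} if $I(W_t)\geq2\delta\ell$, and \textit{poor} otherwise.

Let $\mathcal B$ be the event that some $x_t$ with $|t|\leq4n$ lies within $e^{-\ell}$ of the boundary of an atom. Then $\bP(\mathcal B)\leq Cne^{C_1m-\ell}\leq\delta$. The maps $F^{\pm1}$ are uniformly Lipschitz. So if $C_2$ is large, then outside $\mathcal B$ and for $|s|,|t|\leq3n$,
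\begin{equation}\label{close}
\begin{aligned}
d(x_s,x_t)\leq C_0r_j&\ \Longrightarrow\ W_s=W_t,\\
d(x_s,x_t)\leq C_0r_{j'}&\ \Longrightarrow\ W_s=W_t\text{ and }V_s=V_t.
\end{aligned}
\end{equation}

\begin{lem}\label{poor}
We have $\bE\big(S_1(-\ell,\ell);\,W_0\text{ is poor}\big)\leq C\delta\ell$.
\end{lem}

\begin{proof}
Write $S=S_1(-\ell,\ell)$, and let $\Sigma$ be the sum of $S_1$ over the $2\ell/m$ subintervals of length $m$. Then
$$\frac{\alpha}{1+\alpha}S=\Big(S-\frac\Sigma{1+\alpha}\Big)+\frac{\Sigma-S}{1+\alpha}.$$
By Lemma \ref{curves}, the first term has average at most $2\delta\ell+C\ell/m+Cm\leq C\delta\ell$ on the cylinder of each poor word. The second term is nonnegative, and has expectation at most $C\delta\ell$ by \eqref{plateau1}.
\end{proof}

\subsection{An upper bound for the recurrence of rich words}

\begin{prop}\label{recurrence}
The probability that $W_0$ is rich and $W_s=W_0$ for some $s$ with $0<|s|\leq n$ is at most $C\delta$.
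\end{prop}

Let $-\tau_1>-\tau_2$ be the last two negative times at which the word $W_0$ occurs. They are finite almost surely. For fixed $\omega$, the map $x\mapsto x_{-\tau_1}$ is the first return map of $F^{-1}$ to the set where $W_0$ takes its given value. Hence it preserves $\mu$, and so does its square $x\mapsto x_{-\tau_2}$. In particular, the waiting times for $W_0$ in the future and in the past have the same law on each such set.

For $t\geq\ell$, define the conditional information
$$I'_t=-\log\mu\big(W_t\mid Z_{[0,t-\ell)}\big).$$

\begin{lem}\label{local}
For $\ell\leq t\leq12T$ we have $\bE|I(W_t)-I'_t|\leq C\delta^4\ell$. Moreover, each of the following events has probability at most $C\delta$:
\begin{enumerate}
\item[(a)] $W_t$ is rich and $I'_t<\delta\ell$, for any given $t$ in this range;
\item[(b)] $W_0$ is rich and $W_s=W_0$ for some $s$ with $0<|s|\leq10T$;
\item[(c)] $W_0$ is rich and $I(V_0)<\delta^2\ell'/2$.
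\end{enumerate}
\end{lem}

\begin{proof}
Let $t_*=D^3\ell/2\geq13T$. By \eqref{plateau2},
$$H(2t_*)-H(t_*)\geq t_*\big(h(\ell)-C\delta^4\big).$$
By concavity, every increment of $H$ before $t_*$ is at least $h(\ell)-C\delta^4$. Therefore
$$\bE I'_t=H(t+\ell)-H(t-\ell)\geq2\ell\big(h(\ell)-C\delta^4\big),$$
while $\bE I(W_t)\leq2\ell h(\ell)$. By \eqref{ratio}, $\bE\exp(I'_t-I(W_t))\leq1$, so $\bE(I'_t-I(W_t))^+\leq1$. This proves the first claim, and (a) follows by Markov's inequality.

For (b), translate to $t=11T$. If $W_t=W_{t-s}$ with $0<s\leq10T$, then $W_t$ is determined by $s$ and $Z_{[0,t-\ell)}$, even if the two occurrences overlap. So the probability that this happens while $I'_t\geq\delta\ell$ is at most $10Te^{-\delta\ell}$. Now use (a). Future occurrences have the same probability.

For (c), translate to $t=\ell'+\ell$ and put $Q=D/2$. Then $I(V_t)=\sum_{q=1}^QI'_{t-2\ell q}$. Among any $Q$ consecutive terms of a sequence of zeros and ones, at most $\delta Q+1$ are ones with fewer than $\delta Q$ ones among their $Q$ predecessors. By stationarity, the probability that $W_t$ is rich while fewer than $\delta Q$ of the words $W_{t-2\ell q}$ are rich is thus at most $\delta+1/Q$.

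If at least $\delta Q$ of these words are rich, then $\sum_qI(W_{t-2\ell q})\geq\delta^2\ell'$. By the first claim, this sum differs from $I(V_t)$ by more than $\delta^2\ell'/2$ with probability at most $C\delta^2$.
\end{proof}

We next consider returns whose previous occurrence is itself far from any earlier one. Let
$$\EE^-=\{W_0\text{ is rich},\ \tau_1\leq n,\ \tau_2\geq2\tau_1\}.$$
Either such a return repeats the long word too, or it does not. We use the bumps of level $j$ in the first case and those of level $j'$ in the second.

\begin{lem}\label{copy}
We have $\bP\big(\EE^-,\ \tau_1>10T,\ V_0=V_{-\tau_1}\big)\leq C\delta$.
\end{lem}

\begin{proof}
We discard $\mathcal B$, and by Lemma \ref{local}(c) we may assume $I(V_0)\geq\delta^2\ell'/2$. By \eqref{ratio}, outside an event of probability $Ce^{dj}e^{-\delta^2\ell'/4}$, every $\beta$ of level $j$ satisfies
\begin{equation}\label{removed}
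\mu_\beta(V_0)\leq e^{\delta^2\ell'/4}\mu[V_0]\leq e^{-\delta^2\ell'/4}.
\end{equation}
Suppose $\tau_1=s$, and put $a=-s-\ell-\ell'$. The word $W_0$ occurs in $(-2s,0)$ only at $-s$. By \eqref{close}, the time $-s$ is $j$-isolated in $[a,-1]$. So $U_\beta(a,-s,-1)$ holds for some $\beta$ of level $j$.

On this event $V_{-s}$ is a function of $(\omega^\beta,x_a)$, while $V_0$ is read from the $F_\beta$-orbit of $x_{-s}$. The map $F_\beta$ preserves $\mu$. So by Lemma \ref{fresh}, the probability that this event holds together with $V_0=V_{-s}$ and \eqref{removed} is at most $e^{C\gamma_j-\delta^2\ell'/4}$.

There are at most $Cne^{dj}$ choices of $s$ and $\beta$. Since $\delta^2\ell'\geq u^3\ell$, the total is less than $\delta$ by \eqref{sizes}.
\end{proof}

\begin{lem}\label{new}
Let $\EE'$ be the part of $\EE^-$ on which $\tau_1>10T$, $V_0\neq V_{-\tau_1}$, and $W_s\neq W_0$ for $0<s\leq T$. Then $\bP(\EE')\leq C\delta$.
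\end{lem}

\begin{proof}
Call $t\in[\ell,T-\ell]$ \textit{marked} if $(\omega,x_t)\in\EE'$ and $I'_t\geq\delta\ell$. By Lemma \ref{local}(a) and stationarity, it suffices to show that the expected number of marked times is at most $C\delta T$.

Let $N_q=10T(5/4)^q$. A marked time $t$ has \textit{class} $q$ if $N_q\leq\tau_1(x_t)<N_{q+1}$. By \eqref{sizes} there are at most $Cu^2$ classes.

Fix a class $q$ and put $a=-\lceil3N_q/2\rceil$. If $t$ has class $q$, then $W_t$ occurs in $Z_{[a,0)}$, at time $t-\tau_1(x_t)$. Since $t-2\tau_1(x_t)<a$, this is the only time in $[a,T]$ other than $t$ with the same short word, and its long word differs from $V_t$. So by \eqref{close}, outside $\mathcal B$ the time $t$ is $j'$-isolated in $[a,T]$.

Put $p=\lceil u^{6/5}D\rceil$. Suppose that $\mathcal B$ does not occur and that the class contains more than $2\ell(p+1)$ times. Then it contains times $t_0<\dots<t_p$ at mutual distances at least $2\ell$, and $U_\beta(a,t_0,T)$ holds for some $\beta$ of level $j'$. Fix $q$, these times and $\beta$, and set
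$$\pi=\prod_{i=1}^p\mu_\beta\big(W_{t_i}\mid Z_{[t_0,t_i-\ell)}\big).$$
A factor is taken to be zero if the conditioning word has $\mu_\beta$-measure zero. We distinguish two cases.

First suppose $\pi>e^{-\delta\ell p/2}$. Apply \eqref{ratio} successively, for fixed $\omega$, conditioning on $Z_{[0,t_i-\ell)}$. This gives
$$\bE\Big(\pi\exp\sum_{i=1}^pI'_{t_i}\Big)\leq1.$$
Since all the $t_i$ are marked, this case has probability at most $e^{-\delta\ell p/2}$.

Now suppose $\pi\leq e^{-\delta\ell p/2}$. On $U_\beta(a,t_0,T)$, the word $Z_{[a,0)}$ is a function of $(\omega^\beta,x_a)$. It supplies a list of at most $2n$ words, which contains every $W_{t_i}$. For a fixed list, the $\mu_\beta$-probability that all the $W_{t_i}$ belong to it and that $\pi\leq e^{-\delta\ell p/2}$ is at most
$$(2n)^pe^{-\delta\ell p/2}.$$
To see this, write the probability of $Z_{[t_0,T)}$ as a product of successive conditional probabilities. Bound the $p$ factors forming $\pi$ by $e^{-\delta\ell p/2}$, and sum from the last letter to the first. Each $W_{t_i}$ then contributes at most $2n$, and every other letter at most $1$. By Lemma \ref{fresh}, the second case has probability at most $e^{C\gamma_{j'}}(2n)^pe^{-\delta\ell p/2}$.

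There are at most $Cu^2T^{p+1}e^{dj'}$ choices of $q$, the times and $\beta$. Since $\delta\ell p\geq u^{11/10}\ell'$, the estimates \eqref{sizes} bound the total probability by $e^{-\delta\ell p/4}$. So outside an event of probability $2\delta$, the number of marked times is at most
$$Cu^2\ell p\leq Cu^{16/5}T/D\leq C\delta T.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{recurrence}]
Lemmas \ref{local}(b), \ref{copy} and \ref{new} give $\bP(\EE^-)\leq C\delta$.

Let $\EE^+$ be the event defined like $\EE^-$, using the first two future occurrences of $W_0$. Then $\bP(\EE^+)\leq C\delta$ by the same proofs with time reversed. Indeed, the function $H$ and the notion of a rich word are unchanged. The word $V_t$ is replaced by the $\ell'$ letters following $W_t$, for which \eqref{close} also holds, and we use the last statement of Lemma \ref{fresh}.

Now suppose that $W_0$ is rich, that $\tau_1\leq n$, and that $(\omega,x)\notin\EE^-$. Then $\tau_2<2\tau_1$. Starting from $x_{-\tau_2}$, the next two occurrences of the same word come after times $\tau_2-\tau_1\leq n$ and $\tau_2>2(\tau_2-\tau_1)$. Thus $(\omega,x_{-\tau_2})\in\EE^+$. The map $x\mapsto x_{-\tau_2}$ preserves $\mu$, so
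$$\bP(W_0\text{ is rich},\ \tau_1\leq n)\leq\bP(\EE^-)+\bP(\EE^+)\leq C\delta.$$
Future occurrences have the same probability.
\end{proof}

\subsection{A lower bound for the exponents}

\begin{proof}[Proof of Proposition \ref{step}]
Call $t\in(0,n)$ a \textit{cut} if $W_t$ is rich and does not occur at any other time within distance $n$ of $t$. Let $Y$ be the sum of $S_k(t-\ell,t+\ell)$ over the odd multiples $t$ of $\ell$ in $(0,n)$ that are not cuts. By Lemma \ref{poor} and Proposition \ref{recurrence},
$$\bE Y\leq C\delta n.$$
We work outside $\mathcal B$ and the exceptional event of Lemma \ref{angle}. By \eqref{close}, every cut is then $j$-isolated in $[0,n]$.

Divide $[0,n)$ into blocks of length $T$. In each block containing a cut, let $t_i^-\leq t_i^+$ be the first and last cuts. Apply Lemma \ref{angle} at these times in succession. Since $S_k\geq0$, we may drop the pieces between different blocks, and we obtain
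$$S_k(0,n)\geq\sum_iS_k(t_i^-,t_i^+)-C\gamma_j\frac nT.$$
The complement of the intervals $[t_i^-,t_i^+]$ contains no cuts. Apart from at most $C\ell$ times per block, it is covered by the intervals counted in $Y$. By subadditivity,
$$\sum_{i<n/T}S_k(iT,(i+1)T)\leq S_k(0,n)+Y+C(\gamma_j+\ell)\frac nT.$$
We have $\gamma_j+\ell\leq\delta T$, and the discarded events have probability at most $C\delta$. Taking expectations gives $L_k(T)\leq L_k(n)+C\delta$. Finally $L_k(N)\leq L_k(T)$, because $T\leq N$ are powers of two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $u=\log(N/J)$. If $u$ is bounded, the claim follows by enlarging $C$. Otherwise iterate Proposition \ref{step}. After $i$ steps the parameter $u$ has been replaced by a number at least $u^{2^i}$. Hence
$$L_k(N)-\mathbb E\Lambda_k(F)\leq C\sum_{i\geq0}u^{-2^i/10}\leq Cu^{-1/10}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
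Let $\eta>0$. Choose $A\geq2$ so that the bound in Theorem \ref{main2} is less than $\eta$ when $N\geq AJ$. Every realization of $F=\Phi\circ g$ satisfies $d_{C^1}(F,f)\leq C\eps$. For small $\eps$, Lemma \ref{short} and Theorem \ref{main2} therefore give
$$\mathbb E\Lambda_k(F)\geq\Lambda_k(f)-2\eta.$$
By upper semicontinuity, $\Lambda_k(F)\leq\Lambda_k(f)+\eta$ for every realization. So $\mathbb E|\Lambda_k(F)-\Lambda_k(f)|\leq4\eta$.

Suppose that $f$ is ergodic. Choose $q$ so that $q^{-1}\log\|\wedge^kDf^q\|$ is within $\eta$ of the constant $\Lambda_k(f)$ in $L^1(\mu)$. For small $\eps$, the corresponding function for $F$ is within $2\eta$ of this constant. Its conditional expectation on the $F$-invariant sets bounds $\lambda_1(F,\cdot)+\dots+\lambda_k(F,\cdot)$ from above. Thus
$$\int\Big(\sum_{i\leq k}\lambda_i(F,x)-\Lambda_k(f)\Big)^+d\mu\leq2\eta.$$
Together with the lower bound on the mean, this bounds the expected $L^1$ distance by $6\eta$. Taking differences in $k$ gives the second claim.
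\end{proof}

\begin{proof}[Proof of Corollary \ref{shy}]
Let $S$ be either of the two sets. Choose $K\geq2$ so that $\mathcal U$ contains a $C^K$-neighborhood of $f$ in $\mathcal D$. Take $K_j=K+\log^+(j/J)$, so that $\Phi\in\mathcal D$. For small $\eps$, Theorem \ref{main1} gives
$$\mathbb P(\Phi\circ g\in S)\geq\tfrac12\quad\text{for all }g\in\mathcal V=\{g\in\mathcal D:d_{C^K}(g,f)<\eps\}.$$
Let $\sigma$ be any Borel probability measure on $\mathcal D$. Take $g_0$ in its support and put $b=g_0^{-1}f$. Then $\sigma\{g:gb\in\mathcal V\}>0$. By Fubini's theorem, some realization $\Phi$ satisfies $\sigma\{g:\Phi gb\in S\}>0$. That is, $\sigma(\Phi^{-1}Sb^{-1})>0$. Hence $S$ is not shy.
\end{proof}

\end{document}
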